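\documentclass[11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{The Stefan problem and convex ice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that ice filling a bounded convex container in $\R^n$, $n\ge 2$, whose wall is held at a constant temperature, stays convex under the one-phase Stefan problem. Its boundary is instantly smooth and positively curved, and remains so until the ice disappears at a single point. The square root of the melting time is a concave function of position and satisfies a Brunn-Minkowski inequality. We also show that convexity can be lost if the ice starts below the melting temperature.
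\end{abstract}

\maketitle

\section{Introduction}

The one-phase Stefan problem describes the melting of ice which is at temperature zero. Suppose that a bounded domain $K\subset \R^n$ is initially full of such ice, and that its wall is then held at a constant temperature $c>0$. At time $t$ the ice occupies a set $I_t\subset K$, and the temperature $u$ of the surrounding water satisfies
\begin{equation}\label{stefan}
\begin{split}
u_t&=\Delta u \ \text{ in } K\setminus I_t,\\
u&=c \ \text{ on } \partial K, \qquad u=0 \ \text{ on } I_t,
\end{split}
\end{equation}
while $\partial I_t$ moves into the ice with normal speed $|\nabla u|$. With the sign of the temperature reversed, this is the classical problem of the inward solidification of a liquid in a mould.

The free boundary can become singular, for instance when a neck of ice pinches off. By work of Caffarelli \cite{C} and Kinderlehrer-Nirenberg \cite{KN} it is smooth wherever the ice has positive density. Figalli-Ros-Oton-Serra \cite{FRS} proved that the remaining singular set has parabolic dimension at most $n-1$, which is optimal in general. The disappearance of ice at a point has been analyzed formally in \cite{AHV, MKR}, for radial solutions in \cite{HV, HR, KW}, and near isolated singular points in \cite{FRT}. These works do not tell us which non-radial initial shapes stay smooth until they vanish at a point.

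For mean curvature flow, convexity is such a condition, by the theorems of Gage-Hamilton \cite{GH} and Huisken \cite{Hu}. For the Stefan problem, Daskalopoulos-Lee \cite{DL} sought all-time smoothness through the log concavity of the temperature in a convex region of water. However, Chau-Weinkove \cite{CW} showed that $\alpha$-concavity of the temperature, for $0\le \alpha<1/2$, can be destroyed instantly, together with the convexity of the free boundary. Their work raises the question of whether any concavity survives in the Stefan problem.

Our main result is that the analogue of the Gage-Hamilton-Huisken theorem does hold for (\ref{stefan}). The quantity which stays concave is built from the time integral of the temperature.

We first say what we mean by a solution. Following Duvaut \cite{Du} and Friedman-Kinderlehrer \cite{FK}, put $w(x,t)=\int_0^t u(x,t')\,dt'$. Then (\ref{stefan}) becomes the obstacle problem
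\begin{equation}\label{obs0}
w\ge 0,\quad w_t-\Delta w=-\chi_{\{w>0\}} \ \text{ in } K\times(0,\infty),\qquad w=ct \ \text{ on } \partial K,\qquad w(\cdot,0)=0 .
\end{equation}
This has a unique solution for all time (see Section \ref{prelim}), and we define $u=w_t$ and $I_t=\{x\in K \ | \ w(x,t)=0\}$. The \emph{melting time} of a point $x\in K$, and that of the whole container, are
$$\tau(x)=\max\{t \ | \ x\in I_t\},\qquad T=T(K)=\max_K \tau .$$

\begin{theorem}\label{maintheorem}
Let $n\ge 2$, let $K\subset\R^n$ be any bounded convex domain and let $c>0$. There is a point $x_*\in K$ such that the solution of \eqref{obs0} has the following properties.
\begin{enumerate}
\item[(i)] For $0<t<T$, the ice $I_t$ is a convex body with $C^\infty$ boundary and strictly positive principal curvatures, and $u$ is a classical solution, smooth up to the free boundary.
\item[(ii)] $I_T=\{x_*\}$, and $I_t\subset \ov{B}_{C\sqrt{T-t}}(x_*)$ for $0<t<T$ and a constant $C=C(K,c)$.
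\item[(iii)] The function $\sqrt{\tau}$ is concave on $K$ and smooth on $K\setminus\{x_*\}$. For each compact set $E\subset K$ there is $\delta>0$ such that $D^2\sqrt{\tau}\le -\delta\, \mathrm{Id}$ on $E\setminus\{x_*\}$.
\end{enumerate}
In particular, $(x_*,T)$ is the only singular point of the free boundary.
\end{theorem}

No regularity or symmetry of $K$ is assumed, and there is no restriction on $c$. The starting point is the following root concavity property, which also compares different containers.

\begin{theorem}\label{thmBM}
Let $K$ be a bounded convex domain. Then $\sqrt{ct-w(x,t)}$ is a concave function of $(x,\sqrt t)$. Moreover, if $K=\kappa_0K_0+\kappa_1K_1$ for bounded convex domains $K_0,K_1$ and $\kappa_0,\kappa_1>0$ with $\kappa_0+\kappa_1=1$, then
$$\kappa_0 I_{t_0}(K_0)+\kappa_1 I_{t_1}(K_1)\subset I_t(K),\qquad \text{where } \sqrt t=\kappa_0\sqrt{t_0}+\kappa_1\sqrt{t_1},$$
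and consequently
$$T(K)^{1/2}\ge \kappa_0 T(K_0)^{1/2}+\kappa_1 T(K_1)^{1/2}.$$
\end{theorem}

Equality holds in the last inequality when $K_0$ and $K_1$ are homothetic. Convexity of the ice also persists for a class of non-constant data. Suppose that the wall temperature is $g(t)$ and the latent heat is $L(x)$, so that the free boundary has speed $|\nabla u|/L$.

\begin{theorem}\label{thmgeneral}
Let $K$ be a bounded convex domain and let $L\in C(\ov K)$ be positive and concave. Let $g\in C([0,\infty))$ be positive for $t>0$ and concave as a function of $\sqrt t$. Then $I_t$ is convex, or empty, for every $t>0$.
\end{theorem}

On the other hand, it is essential that the ice is at the melting temperature. If it starts at temperature $-b<0$, we obtain the two-phase Stefan problem, which is recalled in Section \ref{sectionlast}.

\begin{theorem}\label{thmtwo}
Let $n\ge 2$ and $b>0$. For every sufficiently small $c>0$ there is a bounded convex domain $K\subset\R^n$ with the following property. For the two-phase Stefan problem in $K$ with initial temperature $-b$ and wall temperature $c$, at time $t=1$ there are two points where $u<0$, and a point on the segment between them where $u>0$.
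\end{theorem}

We add some remarks on earlier work and on the scope of these results.

\begin{enumerate}
\item For the stationary obstacle problem, convexity of the coincidence set goes back to Friedman-Phillips \cite{FP} and Kawohl \cite{Ka}. For parabolic equations without a free boundary, Ishige-Salani \cite{IS} proved power concavity in the variables $(x,\sqrt t)$, building on Kennington \cite{Ke} and Borell \cite{Bo}; see \cite{ILS} for Minkowski combinations. The interior computation in Section \ref{sectionconcave} is the one in \cite{IS}. What we add there is the observation that $ct-w$ solves their equation below an obstacle which is compatible with this kind of concavity.

\item Root concavity gives the convexity and smoothness of $I_t$, but it would still allow the ice to collapse onto a segment or a disk. To exclude this we derive a differential inequality for the smallest eigenvalue of the space-time Hessian, in the spirit of the constant rank theorems of \cite{CF2, CMS, SW}. Its coefficients stay bounded up to the free boundary and up to the time $T$, and this lets us bound the eigenvalue from below by a positive multiple of the temperature. A related barrier argument is used in \cite[Section 3]{FRS} to prove $D^2w\ge -Cw_t$ for general solutions.

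\item We do not determine the asymptotic shape of the ice at $(x_*,T)$. Nor do we treat a convex block of ice which is initially surrounded by warm water.
\end{enumerate}

The paper is arranged as follows. Section \ref{prelim} collects facts about the obstacle problem. Theorems \ref{thmBM} and \ref{thmgeneral} are proved in Section \ref{sectionconcave}. Section \ref{sectionpoint} contains the Hessian estimate and the proof of Theorem \ref{maintheorem}, and Section \ref{sectionlast} contains the proof of Theorem \ref{thmtwo}.

\section{Preliminaries}\label{prelim}

\subsection{Weak solutions and their regularity}

Let $K$ be a bounded convex domain. Let $L\in C(\ov K)$ be positive and locally Lipschitz in $K$, and let $g\in C([0,\infty))$ be nondecreasing and positive for $t>0$. The data in Theorem \ref{thmgeneral} are of this kind, since a nonnegative concave function on $[0,\infty)$ is nondecreasing. Put $\psi(t)=\int_0^t g$. The general form of (\ref{obs0}) is
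\begin{equation}\label{obs}
w\ge 0,\quad w_t-\Delta w=-L\chi_{\{w>0\}} \ \text{ in } K\times(0,\infty),\qquad w=\psi \ \text{ on } \partial K,\qquad w(\cdot,0)=0 .
\end{equation}
Solutions are understood to be continuous on $\ov K\times[0,\infty)$ and to lie in $W^{2,1}_{p,\mathrm{loc}}$ for all $p<\infty$. We write $\W=\{(x,t)\in K\times(0,\infty) \ | \ w>0\}$ for the water region.

We recall the construction by penalization, since we will use the approximate solutions. Let $\beta$ be a smooth nondecreasing function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $w^\ve$ be the classical solution of
$$w^\ve_t-\Delta w^\ve=-L\,\beta(w^\ve/\ve)$$
with the initial and boundary values in (\ref{obs}). It is continuous up to the boundary because $K$ satisfies the exterior ball condition. The maximum principle gives $0\le w^\ve\le\psi$, and $w^{\ve'}\le w^\ve\le w^{\ve'}+\ve$ for $\ve'<\ve$. Hence $w^\ve$ decreases uniformly to a limit $w$, which solves (\ref{obs}) by the interior $L^p$ estimates.

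The following \emph{comparison principle} holds, and implies uniqueness. If $\tilde w\ge0$ satisfies $\tilde w_t-\Delta\tilde w\ge -L$ in a cylinder and $\tilde w\ge w$ on its parabolic boundary, then $\tilde w\ge w$ in the cylinder. Indeed, on the set $\{w>\tilde w\}$ we have $w>0$, so $w-\tilde w$ is subcaloric there.

We will use the following regularity theorem. Continuity of the temperature is due to Caffarelli-Friedman \cite{CF1}, and the second assertion to Caffarelli \cite{C} and Kinderlehrer-Nirenberg \cite{KN}. See also \cite[Sections 1 and 3]{FRS}.

\begin{theorem}\label{thmreg}
Let $w\ge 0$ solve $w_t-\Delta w=-\chi_{\{w>0\}}$ in an open cylinder, with $w_t>0$ in $\{w>0\}$. Then $w_t$ is continuous and vanishes on $\{w=0\}$. Suppose that $(x_0,t_0)\in\partial\{w>0\}$ and that $\{w(\cdot,t_0)=0\}$ has positive density at $x_0$. Then near $(x_0,t_0)$ the free boundary is a $C^\infty$ hypersurface in space-time, and $w$ is $C^\infty$ up to it from the side $\{w>0\}$.
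\end{theorem}

\subsection{An elementary lemma}

Define
$$y=\psi-w,\qquad y^\ve=\psi-w^\ve .$$
These functions vanish on the parabolic boundary of $K\times(0,\infty)$, and
\begin{equation}\label{yeq}
g\le y^\ve_t-\Delta y^\ve\le L+g \ \text{ in } K\times(0,\infty),\qquad y_t-\Delta y=L+g \ \text{ in } \W .
\end{equation}

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item[(a)] $0<y^\ve\le y\le\psi$ in $K\times(0,\infty)$, and $y\le (\max L+g(t))(\operatorname{diam}K)^2$.
\item[(b)] $0\le w_t\le g$. In particular both $w$ and $y$ are nondecreasing in $t$.
\item[(c)] Let $L\equiv 1$ and $g\equiv c$. Then $w_t>0$ in $\W$. If $B_r(x_0)\subset I_{t_0}$, then $x_0\in I_{t_0+r^2/(2nc)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Positivity in (a) follows from (\ref{yeq}). For the last bound in (a), compare $y^\ve$ on $K\times(0,t)$ with the function $(\max L+g(t))((\operatorname{diam}K)^2-|x-x_0|^2)/(2n)$, where $x_0\in K$.

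For (b), let $h>0$. The comparison principle gives
$$w(x,t)\le w(x,t+h)\le w(x,t)+\psi(t+h)-\psi(t),$$
where the second inequality uses that $g$ is nondecreasing.

In case (c), $w_t$ is nonnegative and caloric in $\W$. If it vanished at $(x,t)\in\W$, then by the strong maximum principle it would vanish at all points $(x,t')\in\W$ with $t'<t$, giving $w(x,t)=0$. Finally, if $B_r(x_0)\subset I_{t_0}$, then $w\le c(t-t_0)$ on $\ov B_r(x_0)$ by (b). So $w\le |x-x_0|^2/(2n)$ on this ball for $t_0\le t\le t_0+r^2/(2nc)$, by comparison.
\end{proof}

For $L\equiv1$ and $g\equiv c$, the lemma shows that $\tau$ is positive and bounded on $K$, and that $I_t=\{\tau\ge t\}$ is a compact subset of $K$ for $t>0$. Hence $T$ is attained. By (c), the set $I_T$ has empty interior.

\section{Concavity of the integrated temperature}\label{sectionconcave}

Let $K=\kappa_0K_0+\kappa_1K_1$ as in Theorem \ref{thmBM}. We treat two cases at once:
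\begin{enumerate}
\item[(A)] $L\equiv1$, $g\equiv c$ and $\alpha=1/2$;
\item[(B)] $K_0=K_1=K$, the data $L,g$ are as in Theorem \ref{thmgeneral}, and $\alpha=1/3$.
\end{enumerate}
Write $s=\sqrt t$ and define
$$v(x,s)=y(x,s^2)^\alpha,\qquad \Psi(s)=\psi(s^2)^\alpha,\qquad F(x,s)=L(x)+g(s^2).$$
Let $v_0$ and $v_1$ be the functions corresponding to $v$ for the containers $K_0$ and $K_1$. Then $v\le\Psi$, with equality in $K\times(0,\infty)$ exactly on the ice.

The obstacle $\Psi$ is concave. In case (A) it is the linear function $\sqrt c\,s$. In case (B), $\psi(s^2)=\int_0^s 2r g(r^2)\,dr$ is the volume of the slice at height $s$ of the convex set
$$\{(s,r,z_1,z_2)\in\R^4 \ | \ 0<r<s,\ 0<z_1<2r,\ 0<z_2<g(r^2)\},$$
so its cube root is concave by the Brunn-Minkowski inequality.

\begin{theorem}\label{thmconcave}
In cases \emph{(A)} and \emph{(B)}, for all $P_i\in\ov K_i\times[0,\infty)$ we have
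$$v(\kappa_0P_0+\kappa_1P_1)\ge\kappa_0v_0(P_0)+\kappa_1v_1(P_1).$$
\end{theorem}

\begin{proof}
For $p\in\R^n$ and $\sigma\in\R$ define
$$H_{p,\sigma}(x,s,z)=\alpha z^{3-1/\alpha}F(x,s)+\Big(\frac1\alpha-1\Big)|p|^2z-\frac{\sigma z^2}{2s},\qquad z\ge0 .$$
Here $z^0=1$, and $z^2/s$ means $0$ when $z=s=0$. The first term is $(1+c)z/2$ in case (A) and $F(x,s)/3$ in case (B). Since $z^2/s$ is convex, $H_{p,\sigma}$ is concave in $(x,s,z)$ whenever $\sigma\ge0$. It is nonnegative when $z=0$.

Let $v_i^\ve(x,s)=y_i^\ve(x,s^2)^\alpha$ be defined from the penalized solution in $K_i$. By (\ref{yeq}),
\begin{equation}\label{veq}
-v^2\Delta v=H_{\nabla v,\,v_s}(x,s,v)\quad\text{in the water region,}
\end{equation}
while $v_i^\ve$ satisfies the same relation with ``$\le$'' at \emph{every} point of $K_i\times(0,\infty)$.

Fix $\ve,\delta>0$, write $P_i=(x_i,s_i)$ and $P=(x,s)=\kappa_0P_0+\kappa_1P_1$, and consider
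$$\Phi(P_0,P_1)=\kappa_0v_0^\ve(P_0)+\kappa_1v_1^\ve(P_1)-v(P)-\delta s .$$
It suffices to show that $\Phi\le0$. Suppose not. By Lemma \ref{basic}(a), $v_i^\ve=o(s_i)$ as $s_i\to\infty$, so $\Phi$ attains a positive maximum. At a maximum point put
$$z_i=v_i^\ve(P_i),\qquad z=\kappa_0z_0+\kappa_1z_1 .$$
Then $z>v(P)\ge 0$. Note that $z_i>0$ if and only if $P_i\in K_i\times(0,\infty)$. This holds for at least one $i$, and hence $P\in K\times(0,\infty)$ and $v(P)>0$. Moreover
$$v(P)<z\le\kappa_0\Psi(s_0)+\kappa_1\Psi(s_1)\le\Psi(s).$$
Thus $P$ lies in the water region, where $v$ is a classical solution of (\ref{veq}).

Put $p=\nabla v(P)$ and $\sigma=v_s(P)+\delta$. By Lemma \ref{basic}(b), $\sigma>0$. For each $i$ with $z_i>0$, the first order conditions give $\nabla v_i^\ve(P_i)=p$ and $\partial_sv_i^\ve(P_i)=\sigma$. Now move each $x_i$ to $x_i+z_ih$, for small $h\in\R^n$. A point on the parabolic boundary stays fixed, and $x$ moves to $x+zh$. Taking the Laplacian of $\Phi$ in $h$ at $h=0$, we obtain
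\[
-z^2\Delta v(P)\le-\sum_{z_i>0}\kappa_iz_i^2\Delta v_i^\ve(P_i)\le\sum_{i=0,1}\kappa_iH_{p,\sigma}(P_i,z_i)\le H_{p,\sigma}(P,z).
\]
Divide by $z^2$. Since $z>v(P)$ and $\sigma>v_s(P)$, we have at $P$
\[
\begin{split}
-\Delta v&\le\alpha z^{1-1/\alpha}F+\Big(\frac1\alpha-1\Big)\frac{|p|^2}{z}-\frac{\sigma}{2s}\\
&<\alpha v^{1-1/\alpha}F+\Big(\frac1\alpha-1\Big)\frac{|p|^2}{v}-\frac{v_s}{2s}.
\end{split}
\]
This contradicts (\ref{veq}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmBM} and \ref{thmgeneral}]
Taking $K_0=K_1=K$ shows that $v$ is concave in both cases. Hence $I_t=\{x\in K \ | \ v(x,\sqrt t)\ge\Psi(\sqrt t)\}$ is convex for $t>0$.

In case (A), suppose that $x_i\in I_{t_i}(K_i)$ for $i=0,1$. Then $v_i(x_i,\sqrt{t_i})=\sqrt{ct_i}$, so Theorem \ref{thmconcave} gives $v(\kappa_0x_0+\kappa_1x_1,\sqrt t)\ge\sqrt{ct}$. This is the asserted inclusion. The choice $t_i=T(K_i)$ gives the inequality for $T$.
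\end{proof}

\section{Shrinking to a point}\label{sectionpoint}

Throughout this section $n\ge2$, $L\equiv1$ and $g\equiv c$. We use $s$ and $t=s^2$ interchangeably as the time variable, so that $\partial_t=(2s)^{-1}\partial_s$. The symbols $\nabla$ and $\Delta$ always refer to $x$. In $\W$ the function $v=\sqrt{ct-w}$ is smooth, and (\ref{veq}) reads
\begin{equation}\label{Geq}
-\Delta v=G:=\frac{\gamma}{v}-\frac{v_s}{2s},\qquad \gamma:=\frac{1+c}{2}+|\nabla v|^2 .
\end{equation}
Let $N=-D^2_{(x,s)}v$ be the negative of the Hessian of $v$ in all $n+1$ variables, and let $\lambda$ be its smallest eigenvalue. By Theorem \ref{thmconcave}, $\lambda$ is a nonnegative continuous function on $\W$. Our aim is to show that $\lambda\ge\delta u$ near the ice, uniformly up to the time $T$.

\subsection{A differential inequality for the smallest eigenvalue}

In the next lemma the set $E$ is allowed to meet the ice.

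\begin{lemma}\label{lemlambda}
For every compact set $E\subset K\times(0,\infty)$ there is a constant $B$ with the following property. For each $P\in E\cap\W$ there is a smooth function $\Lambda$, defined near $P$, such that $\Lambda\ge\lambda$, $\Lambda(P)=\lambda(P)$ and
\begin{equation}\label{super}
\Delta\Lambda-\Lambda_t\le B(|\nabla\Lambda|+\Lambda)\quad\text{at } P.
\end{equation}
\end{lemma}

\begin{proof}
Since $v$ is positive and concave on $K\times(0,\infty)$, the quantities $1/v$, $1/s$, $|\nabla v|$ and $v_s$ are bounded on $E\cap\W$. So is $\lambda$, because $0\le n\lambda\le-\Delta v=G$. We write $O(\lambda)$ for a term bounded by a constant times $\lambda$, where the constant depends only on these bounds, $n$ and $c$.

Let $P=(x_0,s_0)$, and let $\xi=(e,e_0)\in\R^n\times\R$ be a unit eigenvector of $N(P)$ with eigenvalue $\lambda$. A subscript $\xi$ on $v$ or $G$ denotes differentiation in this constant direction, and $N_{\xi\xi}=-v_{\xi\xi}$. At $P$,
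\begin{equation}\label{eigen}
\nabla v_\xi=-\lambda e,\qquad v_{s\xi}=-\lambda e_0,\qquad v_{\xi\xi}=-\lambda .
\end{equation}
Define the bounded constants $a=v_\xi(P)/v(P)$ and $a_0=e_0/s_0$, and put
$$X(x)=\xi+a\,(x-x_0,0),\qquad q=N(X,X),\qquad \Lambda=q/|X|^2 .$$
Then $\Lambda\ge\lambda$, with equality at $P$. At $P$ we have $q_s=\partial_sN_{\xi\xi}$ and $\nabla q=\nabla N_{\xi\xi}+O(\lambda)$. Using $-\Delta v=G$, we also have
\begin{equation}\label{Deltaq}
\Delta q=-\Delta v_{\xi\xi}-4a\Delta v_\xi-2a^2\Delta v=G_{\xi\xi}+4aG_\xi+2a^2G .
\end{equation}
Differentiating the expression for $G$ in (\ref{Geq}) and using (\ref{eigen}), we find that at $P$
\[
\begin{split}
G_\xi&=-\frac{\gamma a}{v}+\frac{a_0v_s}{2s}+O(\lambda),\\
G_{\xi\xi}&=\frac{2\gamma a^2}{v}-\frac{a_0^2v_s}{s}-\frac2v\nabla v\cdot\nabla N_{\xi\xi}+\frac{\partial_sN_{\xi\xi}}{2s}+O(\lambda).
\end{split}
\]
When we substitute these into (\ref{Deltaq}), the terms in $\gamma a^2/v$ cancel, leaving
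$$\Delta q-q_t+\frac2v\nabla v\cdot\nabla q=-\frac{v_s}{s}(a-a_0)^2+O(\lambda).$$
The first term on the right is nonpositive since $v_s\ge0$. Finally, from $q=\Lambda|X|^2$ we get at $P$
$$q_t=\Lambda_t,\qquad \nabla q=\nabla\Lambda+2a\lambda e,\qquad\Delta q=\Delta\Lambda+4a\,e\cdot\nabla\Lambda+2na^2\lambda,$$
and (\ref{super}) follows.
\end{proof}

\subsection{Strong concavity in the water}

Each time slice $K\setminus I_t$ of $\W$ is connected, because $n\ge2$ and $I_t$ is a compact convex subset of $K$. We first use this to show that $y$ depends strictly monotonically on the container.

\begin{lemma}\label{strict}
Let $K'\subsetneq K$ be a convex domain, and let $y'$ be the function $y$ for the container $K'$. If $t>0$ and $x\in K'\setminus I_t(K')$, then $y(x,t)>y'(x,t)$.
\end{lemma}

\begin{proof}
By comparison, $y\ge y'$ on $K'\times(0,\infty)$. Fix $t$ and let $Z$ be the set of points of $K'\setminus I_t(K')$ at which $y(\cdot,t)=y'(\cdot,t)$. It is relatively closed. Near a point of $Z\times\{t\}$ both functions lie below the obstacle $ct$, so $y-y'$ is nonnegative and caloric there. Hence $Z$ is open by the strong maximum principle. If $Z$ were nonempty it would be all of $K'\setminus I_t(K')$, and then $y(\cdot,t)=0$ on $\partial K'$. This is impossible, since $\partial K'$ meets $K$.
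\end{proof}

\begin{proposition}\label{proppos}
$\lambda>0$ everywhere in $\W$.
\end{proposition}

\begin{proof}
Suppose that $\lambda$ vanishes at a point of $\W$ with time coordinate $\bar s$. By Lemma \ref{lemlambda}, $\lambda$ is a nonnegative viscosity supersolution of $\lambda_t=\Delta\lambda-B(|\nabla\lambda|+\lambda)$ locally in $\W$, so the parabolic strong maximum principle applies to it. The time slices of $\W$ are connected and increasing. It follows that $\lambda\equiv0$ on $\W\cap\{s\le\bar s\}$. We will contradict this by finding a point of that set at which $N>0$.

Choose $p\in\R^n\setminus\{0\}$ with $|p|\operatorname{diam}K<\max_K v(\cdot,\bar s)$. Let $z\in\partial K$ maximize $p\cdot x$ over $\ov K$, and let $x_1$ maximize $v(x,\bar s)+p\cdot(x-z)$ over $\ov K$. The latter maximum $m$ is positive by the choice of $p$. Hence $x_1\in K$ and $\nabla v(x_1,\bar s)=-p\ne0$. Since $\nabla w=0$ on the ice, $(x_1,\bar s)$ is a point of the water region.

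The function
$$\phi(x,s)=v(x,s)+p\cdot(x-z)-ms/\bar s$$
is nonpositive on the whole boundary of $K\times(0,\bar s)$. At the point $Q=((x_1+z)/2,\bar s/2)$ it equals $v(Q)-\frac12v(x_1,\bar s)$. Let $K'=(K+z)/2\subsetneq K$. By scaling, $y'(x,t)=\frac14y(2x-z,4t)$. Thus $Q$ lies in the water region of $K'$, and $\sqrt{y'}$ takes the value $\frac12v(x_1,\bar s)$ there. Lemma \ref{strict} now gives $\phi(Q)>0$.

Therefore, for small $\ve>0$, the function $\phi+\ve(|x|^2+s^2)$ attains its maximum over $\ov K\times[0,\bar s]$ at an interior point. At this point $\nabla v=-p-2\ve x\ne0$, so it belongs to $\W$, and $N\ge2\ve\,\mathrm{Id}$ there. This is the desired contradiction.
\end{proof}

\subsection{A lower bound up to the extinction time}

\begin{proposition}\label{propbound}
For every $t_1\in(0,T)$ there are $\delta,\eta>0$ such that
$$\lambda\ge\delta u\qquad\text{on } \{0<w\le\eta,\ t_1\le t\le T\}.$$
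\end{proposition}

\begin{proof}
Put $t_0=t_1/2$. For $0<\eta\le ct_0/2$, the set
$$E_\eta=\{w\le\eta,\ t_0\le t\le T\}$$
is a compact subset of $K\times(0,\infty)$. Let $B$ be the constant of Lemma \ref{lemlambda} for $E_{ct_0/2}$. Fix a smooth function $\theta(t)\ge0$ with $\theta(t_0)>0$, $|\theta'|\le1$ and $\theta=0$ for $t\ge t_1$. Define
$$\zeta=u+u^2+Aw,\qquad A=\frac{B^2(1+2c)^2}{4}+2B(c+c^2)+4 .$$
The functions $\nabla w$ and $\zeta$ are continuous and vanish on $\{w=0\}$, by Theorem \ref{thmreg}. So we can choose $\eta$ small enough that
$$B(|\nabla w|+w)\le\tfrac12\ \text{ on } E_\eta,\qquad \zeta\le\theta(t_0)\ \text{ on } E_\eta\cap\{t=t_0\}.$$
In $\W$ we have $\Delta\zeta-\zeta_t=2|\nabla u|^2+A$. Since $0\le u\le c$, on $E_\eta\cap\W$ we also have
\[
B(|\nabla\zeta|+\zeta)\le B(1+2c)|\nabla u|+B(c+c^2)+\frac A2\le2|\nabla u|^2+A-2 .
\]
Hence
\begin{equation}\label{sub}
(\Delta-\partial_t)(\zeta-\theta)>B(|\nabla\zeta|+\zeta)\qquad\text{on } E_\eta\cap\W .
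\end{equation}

The set $E_\eta\cap\{w=\eta\}$ is a compact subset of $\W$. By Proposition \ref{proppos} there is $\delta>0$ such that $\delta\zeta\le\lambda$ on it. We claim that $\delta(\zeta-\theta)\le\lambda$ on $E_\eta\cap\W$. The proposition follows from this, since $\zeta\ge u$.

Suppose that the claim is false. The difference $\delta(\zeta-\theta)-\lambda$ is nonpositive where $t=t_0$ or $w=\eta$. Its upper limit as we approach $\{w=0\}$ is also nonpositive, because $\lambda\ge0$. So it attains a positive maximum at a point $P$ with $0<w<\eta$ and $t_0<t\le T$. Let $\Lambda$ be the function given by Lemma \ref{lemlambda} at $P$. Then $\delta(\zeta-\theta)-\Lambda$ has a local maximum at $P$ among points with $t\le T$. At $P$ we therefore have $\nabla\Lambda=\delta\nabla\zeta$ and $\Lambda<\delta\zeta$, and by (\ref{sub}),
$$\Delta\Lambda-\Lambda_t\ge\delta(\Delta-\partial_t)(\zeta-\theta)>B(|\nabla\Lambda|+\Lambda).$$
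This contradicts (\ref{super}).
\end{proof}

\subsection{Proof of Theorem \ref{maintheorem}}

Write $S=\sqrt\tau$. The set
$$\{(x,s)\in K\times[0,\infty) \ | \ s\le S(x)\}=\{(x,s)\in K\times[0,\infty) \ | \ v(x,s)\ge\sqrt c\,s\}$$
is convex by Theorem \ref{thmBM}. So $S$ is concave, hence locally Lipschitz, and its graph is the free boundary.

For $0<t<T$ the convex set $I_t$ contains the nonempty open set $\{S>\sqrt t\}$. It therefore has positive density at each of its points. By Lemma \ref{basic}(c) and Theorem \ref{thmreg}, the free boundary is smooth for $0<t<T$, and $w$ is smooth up to it. Since this smooth hypersurface is a locally Lipschitz graph, $S$ is smooth on $K\setminus I_T$. By concavity, $\nabla S\ne0$ there.

Next we pass to the boundary in Proposition \ref{propbound}. Fix $t_1\in(0,T)$ and a point $x_0$ with $\sqrt{t_1}\le S(x_0)<\sqrt T$, and put $\rho=s-S(x)$. Both $w$ and its first derivatives vanish on $\{\rho=0\}$. So near $(x_0,S(x_0))$, on the side $\rho\ge0$, we can write $w=f\rho^2$ with $f$ smooth. The equation $\Delta w=1+u$ gives $2f|\nabla S|^2=1$ on $\{\rho=0\}$, so $f>0$. Then
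$$v=\sqrt c\,s-\tilde f\rho^2,\qquad \tilde f=\frac{f}{\sqrt c\,s+v},$$
where $\tilde f$ is smooth and positive, and equals $f/(2\sqrt c\,s)$ on $\{\rho=0\}$.

Let $e\in\R^n$ and $\xi=(e,e\cdot\nabla S(x_0))$. At the point $(x_0,S(x_0)+h)$, for small $h>0$, we have $\rho=h$, $\rho_\xi=0$ and $\rho_{\xi\xi}=-S_{ee}(x_0)$. Hence at this point
$$N(\xi,\xi)=(\tilde f\rho^2)_{\xi\xi}=-2\tilde f h\,S_{ee}(x_0)+O(h^2),\qquad u=\frac{w_s}{2s}=2\sqrt c\,\tilde f h+O(h^2).$$
Proposition \ref{propbound} gives $N(\xi,\xi)\ge\delta u|\xi|^2\ge\delta u|e|^2$. Dividing by $h$ and letting $h\to0$, we obtain
\begin{equation}\label{D2S}
D^2S\le-\delta'\,\mathrm{Id}\quad\text{on } I_{t_1}\setminus I_T,\qquad \delta'=\delta\sqrt c .
\end{equation}
As $t_1$ is arbitrary, every level set $\partial I_t=\{S=\sqrt t\}$ with $0<t<T$ has strictly positive principal curvatures. This proves (i).

We claim that $\tilde S=S+\delta'|x|^2/2$ is concave on the convex set $I_{t_1}$. Consider a line which meets $I_T$ in at most one point. Along this line $\tilde S$ is concave away from that point, by (\ref{D2S}). At the point itself the slope of $\tilde S$ can only jump downwards, because $S$ is concave. So $\tilde S$ is concave along the line. The set $I_T$ is convex with empty interior, so it lies in a hyperplane, and such lines are dense. The claim follows by continuity.

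Now let $x_*\in I_T$. Since $S$ has its maximum at $x_*$, the claim gives
$$S(x)\le\sqrt T-\frac{\delta'}{2}|x-x_*|^2\qquad\text{for } x\in I_{t_1}.$$
Hence $I_T=\{x_*\}$, and for $t_1\le t<T$ every $x\in I_t$ satisfies
$$|x-x_*|^2\le \frac{2(\sqrt T-\sqrt t)}{\delta'}\le\frac{2(T-t)}{\delta'\sqrt T}.$$
For $t<t_1$ the bound in (ii) holds after increasing $C$. Finally, every compact subset of $K$ lies in $I_{t_1}$ for some $t_1>0$, so (iii) follows from (\ref{D2S}). This proves Theorem \ref{maintheorem}. \qed

\section{Convexity breaking for subcooled ice}\label{sectionlast}

In this section we prove Theorem \ref{thmtwo}. In terms of the enthalpy $h$, the two-phase problem is
\begin{equation}\label{two}
h_t=\Delta u,\quad u=\min(h,0)+\max(h-1,0),\qquad u=c \ \text{ on }\partial K,\qquad h(\cdot,0)=-b .
\end{equation}
It has a unique bounded weak solution, and $-b\le u\le c$. We use the following standard facts. The comparison principle holds for $h$. Two solutions satisfy Kato's inequality $\partial_t(h-\tilde h)_+\le\Delta(u-\tilde u)_+$; see \cite{F, Ca}. The temperature has an interior modulus of continuity which depends only on its $L^\infty$ bound; see \cite{CE, Di}.

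We first show that in one dimension the ice is not convex in the variables $(x,\sqrt t)$. We then transfer this to a thin triangle.

\begin{lemma}\label{oned}
Fix $b>0$ and let $U$ be the temperature for \eqref{two} in the interval $K=(0,2)$. If $c>0$ is sufficiently small, there are points $(x_i,s_i)\in(0,1)\times[1,\infty)$, $i=0,1,2$, such that $(x_1,s_1)$ is the midpoint of the other two and
$$U(x_0,s_0^2)<0,\qquad U(x_1,s_1^2)>0,\qquad U(x_2,s_2^2)<0 .$$
\end{lemma}

\begin{proof}
On the half-line $x>0$, with wall temperature $c$ and initial temperature $-\beta\le0$, the classical self-similar solution of Neumann has water region $\{x<\mu_\beta\sqrt t\}$. Here $\mu_\beta>0$ is determined by
$$J(\mu_\beta)=\frac{\beta e^{-\mu_\beta^2/4}}{\int_{\mu_\beta}^\infty e^{-z^2/4}dz},\qquad J(r):=\frac{c\,e^{-r^2/4}}{\int_0^re^{-z^2/4}dz}-\frac r2 .$$
Write $\mu=\mu_0$. Then $\mu\sim\sqrt{2c}$ as $c\to0$. Since $J'\le-1/2$, for small $c$ we have $0\le\mu-\mu_\beta\le C\beta$ with an absolute constant $C$. We make three comparisons.

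First, comparison with the solution for $b=0$ gives $h\le0$ in the region $\mu\sqrt t<x<2-\mu\sqrt t$. There $U$ solves the heat equation with negative initial values, so
\begin{equation}\label{c1}
U(x,t)<0\qquad\text{if } \mu\sqrt t<x<2-\mu\sqrt t .
\end{equation}

Second, let $d=\mu/4$ and $k=\pi/(2-2d)$. Define a temperature which is symmetric about $x=1$ by
$$\tilde U=c(1-x/d)\ \text{ on }[0,d],\qquad \tilde U=-be^{-k^2t}\sin(k(x-d))\ \text{ on }[d,2-d].$$
Give it the enthalpy $\tilde U$ on the middle interval and $1+\tilde U$ elsewhere. The jump of $\tilde U_x$ at $x=d$, and at $x=2-d$, is $c/d-bke^{-k^2t}$. This is negative for $t\le1$ when $c$ is small, since $c/d=O(\sqrt c)$. So $\tilde U$ is a supersolution for $t\le1$, and
\begin{equation}\label{c2}
U(\mu/2,1)<0 .
\end{equation}

Third, comparison with the solution with wall temperature zero gives $h\ge-Cbe^{-\pi^2t/4}$ for $t\ge1$. Put $t_*=\log(1/c)$. Since $\pi^2/4>2$, we have $h(\cdot,t_*)\ge-c^2$ for small $c$. Comparison with the Neumann solution for $\beta=c^2$, started at time $t_*$, gives
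\begin{equation}\label{c3}
U(x,t)>0\qquad\text{if } t>t_* \text{ and } 0<x<\min\big(1,\ \mu_{c^2}\sqrt{t-t_*}\,\big).
\end{equation}

Now choose
$$s_0=1,\quad s_1=c^{-1/4},\quad s_2=2s_1-1,\qquad x_0=\frac\mu2,\quad x_1=\mu\Big(s_1-\frac18\Big),\quad x_2=\mu\Big(s_2+\frac14\Big).$$
Then $(x_1,s_1)$ is the midpoint of the other two points, and $x_i=O(c^{1/4})$. The two negative signs follow from (\ref{c2}) and (\ref{c1}). As $c\to0$,
$$\mu_{c^2}\sqrt{s_1^2-t_*}\ge(\mu-Cc^2)\Big(s_1-\frac{t_*}{s_1}\Big)=\mu\,(s_1-o(1))>x_1,$$
so the positive sign follows from (\ref{c3}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtwo}]
Take $c$ and $(x_i,s_i)$ as in Lemma \ref{oned}. Write points of $\R^n$ as $(x,z)$ with $x\in\R$ and $z\in\R^{n-1}$. Let $u_\ve$ and $h_\ve$ be the solution of (\ref{two}) in the convex domain
$$K_\ve=\{(x,z) \ | \ 0<x<2\ve z_1,\ z_1<2/\ve,\ |z_j|<1/\ve \text{ for } 2\le j\le n-1\}.$$
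Consider the points
$$P_i=\Big(\frac{x_i}{s_i},\frac{1}{\ve s_i},0,\dots,0\Big)\in K_\ve .$$
We have $P_1=(s_0P_0+s_2P_2)/(s_0+s_2)$, so $P_1$ lies on the segment from $P_0$ to $P_2$. By Lemma \ref{oned} it suffices to show that
\begin{equation}\label{limit}
u_\ve(P_i,1)\to U(x_i,s_i^2)\qquad\text{as }\ve\to0 .
\end{equation}

Fix $i$ and put $\ell=1/s_i\le 1$. Translate in $z_1$ so that $P_i=(\ell x_i,0)$. For $r>0$, the temperature for the slab $\{0<x<2r\}$ is $U_r(x,t)=U(x/r,t/r^2)$; denote its enthalpy by $H_r$. Fix $0<\eta<\ell$ and $R>1$. When $\ve$ is small, the part of $K_\ve$ in $\{|z|<R\}$ lies between the slabs with $r=\ell-\eta$ and $r=\ell+\eta$.

Choose $\varphi(z)\ge0$, smooth and compactly supported in $\{|z|<R\}$, equal to $e^{-\sqrt{1+|z|^2}}$ for $|z|\le R/2$, and satisfying $\Delta\varphi\le C\varphi+Ce^{-R/2}$ with $C=C(n)$. On the two faces of the smaller slab we have $u_\ve\le c=U_{\ell-\eta}$ for $|z|<R$. Also $(u_\ve-U_{\ell-\eta})_+\le(h_\ve-H_{\ell-\eta})_+$. Testing Kato's inequality with $\varphi$, and integrating over the smaller slab, gives
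$$\frac{d}{dt}\int(h_\ve-H_{\ell-\eta})_+\varphi\le C\int(h_\ve-H_{\ell-\eta})_+\varphi+C'R^{n-1}e^{-R/2},$$
where $C'$ depends only on $n$, $b$ and $c$. The integral vanishes at $t=0$. By Gronwall's inequality it is $O(R^{n-1}e^{-R/2})$ for $t\le2$. The same estimate holds for $\int_{K_\ve}(H_{\ell+\eta}-h_\ve)_+\varphi$, because $u_\ve=c\ge U_{\ell+\eta}$ on the part of $\partial K_\ve$ in $\{|z|<R\}$.

Letting $\ve\to0$, then $R\to\infty$, and then $\eta\to0$, we see that $u_\ve\to U_\ell$ in $L^1_{\mathrm{loc}}$ for $0<t<2$. By equicontinuity the convergence is locally uniform. Since $U_\ell(\ell x_i,1)=U(x_i,s_i^2)$, this gives (\ref{limit}) and proves Theorem \ref{thmtwo}.
\end{proof}

\end{document}
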